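# The torsion burst in random simplicial complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Add random $d$-faces one at a time to the complete $(d-1)$-skeleton on $n$ vertices, where $d\ge2$. We prove that one step before the first large $d$-cycle appears, the torsion subgroup of $H_{d-1}$ has order $\exp((\theta_d+o(1))\binom nd)$, for an explicit $\theta_d>0$. We also prove the conjecture of Linial and Peled that the homological phase transition does not depend on the coefficients. Finally, we show that the Łuczak–Peled conjecture on torsion-freeness is true below the transition and false above it.

## 1. Introduction

Fix $d\ge2$ and put $N=\binom nd$. Let $\sigma_1,\sigma_2,\dots$ be a uniformly random ordering of the $d$-simplices on $[n]$. Let $Y_m$ consist of the complete $(d-1)$-skeleton and $\sigma_1,\dots,\sigma_m$, and let $T_m$ be the torsion subgroup of $H_{d-1}(Y_m;\mathbb Z)$. The time $m(c)=\lfloor cN/(d+1)\rfloor$ corresponds to the Linial–Meshulam complex $Y_d(n,c/n)$.

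A *sphere* is the boundary of a $(d+1)$-simplex. A $d$-cycle of a complex is *big* if it is not a linear combination of spheres contained in the complex. Let $\tau$ be the first time at which $Y_m$ has a big real cycle. Let $t$ be the unique root in $(0,1)$ of
$$\varphi(t):=(d+1)(1-t)+(1+dt)\log t=0,$$
and put
$$\mu=-\log t,\qquad c_d=\frac{\mu}{(1-t)^d},\qquad \kappa=\frac{\mu(1-t)}{d+1}.$$

### Previous work

Aronshtam and Linial [1] and Linial and Peled [9] proved that $\tau=m(c_d)+o(N)$ with high probability (whp). The paper [9] also determines the real Betti numbers, and conjectures that the threshold is the same for all coefficient rings. Mészáros [13] lists the mod $p$ Betti numbers as open even for $d=2$.

Łuczak and Peled [10] observed in experiments that a huge torsion group appears just before time $\tau$ and then disappears. They conjectured that $H_{d-1}(Y_d(n,p);\mathbb Z)$ is whp torsion-free whenever $|np-c_d|$ is bounded away from zero. Kahle, Lutz, Newman and Parsons [7] studied this *torsion burst* numerically in detail. To my knowledge, it had not been proved that torsion appears at the transition at all.

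The known integral results concern other regimes or models. The homology $H_{d-1}$ vanishes at $p\sim d\log n/n$ [5, 10, 15]. For determinantal hypertrees, whose law is weighted by the squared order of the torsion group [8], Mészáros [12] proved exponential torsion growth. For $d=2$ in that model, Jung [6] proved Cohen–Lenstra statistics at odd primes.

### Results

Let $\mathcal T$ be the following random tree, whose nodes are alternately called faces and ridges. The root is a face with $d+1$ children, and every other face has $d$ children. Each ridge independently has a $\mathrm{Poisson}(\mu)$ number of children, conditioned to be positive. Let $\nu$ be the expected spectral measure, at the root, of the square of the adjacency operator of $\mathcal T$. Define
$$\theta_d=\frac\kappa2\int\log\lambda\,d\nu(\lambda).$$

**Theorem 1 (the torsion burst).** We have $0<\theta_d<\infty$, and in probability
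$$\frac{\log|T_{\tau-1}|}{N}\to\theta_d,\qquad \frac{\max_m\log|T_m|}{N}\to\theta_d .$$
For every $c>c_d$, we have $N^{-1}\max_{m\ge m(c)}\log|T_m|\to0$ in probability.

**Theorem 2 (all coefficients).**

(a) Whp every group $T_m$ is generated by $o(N)$ elements.

(b) For every $c<c_d$, whp $T_m=0$ for all $m\le m(c)$.

By the universal coefficient theorem, the Betti number formula of [9] therefore holds over all fields simultaneously. Likewise, $c_d$ is the threshold for big cycles over every nonzero coefficient ring.

**Theorem 3.** For every $c>c_d$, the probability that $H_{d-1}(Y_d(n,c/n);\mathbb Z)$ has an element of order two is bounded away from zero.

Linial and Peled also ask for the order of $H_{d-1}$ of the greedy random hypertree. This hypertree accepts $\sigma_m$ whenever doing so creates no real cycle. At time $\tau-1$ it has torsion $T_{\tau-1}$, and adding independent faces can only enlarge the torsion. Theorem 1 and Hadamard's inequality therefore show that the order is $e^{\Theta(n^d)}$ whp.

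The Cohen–Lenstra conjectures of [7] are not addressed here.

### Method

As in [3], we write the order of the torsion as a determinant divided by a regulator, which is the covolume of the lattice of cocycles. We must control both at a random time, when the relevant matrix is nearly square.

A counting argument (§3), together with an analysis of the critical core (§5), gives the following principle. Suppose a positive fraction of all faces lies in, or extremely close to, the span of $Y_m$. Then the cocycles of the core are given by short integer formulas in $o(N)$ coordinates. This bounds both the regulator and the tiny singular values. Moderately small singular values are treated in §4. Exchangeability shows that the principle applies at the right moment (§6).

## 2. Preliminaries

A *face* is a $d$-simplex and a *ridge* is a $(d-1)$-simplex. We write $v\in\sigma$ if $v$ is a ridge of $\sigma$. A complex $X$ is identified with its set of faces, and its *density* is $|X|/\binom n{d+1}$. A ridge is *free* if it has degree one. We use the following notation.

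- $A_X$ is the boundary matrix, and $B(X)\subset\mathbb Z^N$ is its column lattice.
- $T(X)$ is the torsion of $\mathbb Z^N/B(X)$, which equals the torsion of $H_{d-1}(X;\mathbb Z)$.
- $\beta(X;\mathbb F)=\dim H_d(X;\mathbb F)$, and $\beta(X)=\beta(X;\mathbb R)$.
- $\operatorname{cl}(X)$ is the set of faces whose boundary lies in $\mathbb RB(X)$.
- For a set $H$ of ridges, $X[H]$ is the set of faces of $X$ with all ridges in $H$, and $e_X(H)=|X[H]|$.

The statement "whp $Z=o(N)$" means that $Z/N\to0$ in probability. The letter $C$ denotes constants that may change from line to line. We have
$$e_X(H)-|H|\le\beta(X),\qquad \beta(X;\mathbb F_p)=\beta(X)+\dim_{\mathbb F_p} T(X)/pT(X).\tag{1}$$
By Hadamard's inequality, an abelian group with $r$ generators and relators of Euclidean length at most $L\ge1$ has torsion of order at most $L^r$. In particular $|T(X)|\le(d+1)^{N/2}$.

We use the following known facts. They pass between the binomial model and the process by the usual coupling.

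**(K1)** [9, Appendix B] For $c$ in a neighbourhood of $[c_d,\infty)$, the map $\Psi_c(a)=1-e^{-ca^d}$ has exactly three fixed points in $[0,1]$, all simple. The largest, $a(c)$, satisfies $a(c_d)=1-t$.

**(K2)** [9] If $c<c_d$, whp $Y_{m(c)}$ has no big real cycle. If $c>c_d$, whp $\beta(Y_{m(c)})=\Omega(N)$ and $\operatorname{cl}(Y_{m(c)})$ has density $a(c)^{d+1}+o(1)$. The limit of $\dim H_{d-1}(Y_{m(c)};\mathbb R)/N$ tends to $0$ as $c\to\infty$.

**(K3)** [2] Fix $c$ and $k_0$. Whp every nonempty sphere-free subcomplex of $Y_{m(c)}$ with at most $k_0$ faces has a free ridge. The number of spheres is bounded in probability, and whp they are pairwise face-disjoint.

**(K4)** [2, 9] The ridge–face incidence graph of $Y_{m(c)}$ converges locally in probability to the *Poisson tree*. In this tree a ridge has $\mathrm{Poisson}(c)$ children and a face has $d$ children. The same exploration shows that finitely many distinct fixed ridges have asymptotically independent neighbourhoods.

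**(K5)** [4; 9, §3, §4.1, Appendix A] For such trees, with any offspring law of finite mean, the adjacency operator is almost surely essentially self-adjoint. Its resolvent obeys the Schur complement recursion, and local convergence implies weak convergence of spectral measures.

### Small subcomplexes

Given $\eta>0$, call a complex *good* if:

- all ridge degrees are at most $\log n$;
- it has at most $\log n$ spheres, and they are face-disjoint;
- every sphere-free subcomplex with $k\le\eta N$ faces has at least $\eta k$ free ridges.

Subcomplexes of good complexes are good. Among good complexes, having a big cycle is an increasing property. A good complex with a big cycle has a nonzero cycle with sphere-free support, obtained by subtracting multiples of spheres.

The next lemma is a quantitative form of the argument in [2]. A related count appears in [6].

**Lemma 4.** For every $c$ there is $\eta>0$ such that $Y_{m(c)}$ is whp good.

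*Proof.* The degree bound is standard. By (K3), it suffices to find $k_0,\eta$ such that whp every ridge-connected subcomplex $X$ with $k\in[k_0,\eta N]$ faces has at least $k/6$ free ridges.

Suppose $X$ has fewer. Let $X_0\subset X$ be minimal among connected subcomplexes covering the same ridges, and put $j=|X\setminus X_0|$. Then $X_0$ has $\ell\le k/6+(d+1)j$ free ridges.

In the incidence graph of $X_0$, every face is a cut vertex and every cycle contains at least three faces. So in the block tree, every block other than a bridge has degree at least $3$, and the leaves correspond to free ridges. Each face either lies in such a block or has degree $d+1\ge3$ in the block tree. In a tree with $\ell$ leaves, the degrees that are at least $3$ sum to at most $3\ell$. Hence $k-j\le3\ell$, which gives $j\ge k/(6d+8)$.

The expected number of connected subcomplexes with $k-j$ faces is at most $NC^k$. By the Kruskal–Katona theorem, the ridges of one of them span at most $Ck^{1+1/d}$ faces. The expected number of bad $X$ with $k$ faces is therefore at most
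$$\sum_{j\ge k/(6d+8)}NC^k\binom{Ck^{1+1/d}}{j}\Big(\frac Cn\Big)^j\le N\Big(C'(k/N)^{1/(d(6d+8))}\Big)^k.$$
The sum over $k_0\le k\le\eta N$ is $o(1)$ for large $k_0$ and small $\eta$. ∎

Throughout the paper, $\Lambda=\exp(\log^2n)$.

**Lemma 5.** Let $X$ be good and sphere-free. Let $z\neq0$ be a real chain on $X$ with $\|A_Xz\|_2\le\|z\|_1/\Lambda$. Then at least $\eta N$ faces $\rho$ satisfy $|z_\rho|\ge\|z\|_1/\Lambda$.

*Proof.* Order the coordinates so that $|z_1|\ge|z_2|\ge\cdots$. Suppose $k\le\eta N$ and $|z_k|\ge2\|z\|_1/\Lambda$. Each free ridge of the first $k$ faces lies in a later face whose coefficient has absolute value at least $|z_k|/(2\log n)$. There are at least $\eta k/(d+1)$ such later faces.

Starting from $k=1$, we pass $\eta N$ after $O(\log n)$ such steps. All coefficients encountered are at least $\|z\|_1e^{-O(\log n\log\log n)}$, so the hypothesis on $|z_k|$ holds at every step. ∎

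## 3. A structure lemma, and the proof of Theorem 2

We begin with a coning observation in the spirit of [14].

**Lemma 6.** Given $q,\varepsilon>0$, there is a family $\mathcal Z$ of at most $e^{CN}$ complexes, with $C=C(q,\varepsilon)$, that has the following property for large $n$. Let $S$ be any complex and let $H$ be its set of ridges of degree at least $qn$. Then there are a set $R$ of at most $\varepsilon N$ ridges and a member
$$Z=\{\sigma_v:v\in H\setminus R\}\subset S$$
of $\mathcal Z$ such that the ridges of $\sigma_v$ are $v$ and $d$ ridges of $R$.

*Proof.* Choose $k$ with $(1-q)^k\le\varepsilon/2$. By averaging, there is a set $U$ of at most $k$ vertices such that all but $\varepsilon N/2$ ridges $v\in H$ have a face $\sigma_v=v\cup\{u\}\in S$ with $u\in U$. Let $R$ consist of the exceptional ridges and the $O(N/n)$ ridges meeting $U$. There are at most $n^k(k+1)^N$ possibilities for $Z$. ∎

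Fix $\mathbb F=\mathbb F_p$ or $\mathbb R$. For a complex $S$, let $\langle S\rangle$ be the set of faces $\sigma$ with $\partial\sigma=A_Sz$ for some chain $z$ over $\mathbb F$. Over $\mathbb R$ we also require $\|z\|_1\le\Lambda$. A *tower* is a sequence of complexes $S_0\subset S_1\subset\cdots$ with $\langle S_j\rangle\subset S_{j+1}$.

**Lemma 7 (structure lemma).** Given $c,\varepsilon>0$, there is $J$ such that whp the following holds. For every $X\subset Y_{m(c)}$ and every tower with $X\subset S_0$, there are sets of ridges $H,R$ such that:

(i) $H$ contains all ridges of degree at least $\varepsilon n$ in $S_0$;

(ii) $|R|\le\varepsilon N$, and each $v\in H\setminus R$ lies in a face $\sigma_v\in S_J$ whose other ridges are in $R$;

(iii) $\operatorname{rank}_{\mathbb F}A_{S_J}\ge|X|-e_X(H)+|H|-3\varepsilon N$.

*Proof.* Put $m=m(c)$ and $J=\lceil c/\varepsilon\rceil$. Choose $\varepsilon=q_0>q_1>\dots>q_J$ successively so that the families $\mathcal Z_j=\mathcal Z(q_j,\varepsilon)$ of Lemma 6 satisfy
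$$|\mathcal Z_j|\,3^m\,\big(2(d+1)q_{j+1}\big)^{\varepsilon N}\le e^{-N}.$$
For a complex $S$, let $L_j(S)$ be the set of faces of $\langle S\rangle$ that have a ridge of degree less than $q_{j+1}n$ in $\langle S\rangle$. Then $|L_j(S)|\le q_{j+1}nN$.

Fix $Z\in\mathcal Z_j$ and disjoint sets $I_0,I_1\subset[m]$, and expose $X_0=\{\sigma_i:i\in I_0\}$. The probability that $\sigma_i\in L_j(X_0\cup Z)$ for all $i\in I_1$ is at most $(2(d+1)q_{j+1})^{|I_1|}$. By a union bound, whp
$$\big|(Y_m\setminus X_0)\cap L_j(X_0\cup Z)\big|\le\varepsilon N\quad\text{for all }j<J,\ Z\in\mathcal Z_j,\ X_0\subset Y_m.\tag{2}$$

Assume (2), and let $H_j$ be the set of ridges of degree at least $q_jn$ in $S_j$. These sets increase, so some $j<J$ has $e_X(H_{j+1})-e_X(H_j)\le\varepsilon N$. Put $H=H_j$, and take $R$ and $Z\subset S_j$ from Lemma 6. This gives (i) and (ii).

Let $X'=X\setminus X[H_{j+1}]$. Choose $X_0\subset X'$ whose boundaries form a basis for the span of $X'$ modulo the span of $Z$. Over $\mathbb R$, choose such a basis of maximal volume. Every $\sigma\in X'$ satisfies
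$$\partial\sigma=\sum_{\rho\in X_0}a_\rho\partial\rho+\sum_{v\in H\setminus R}b_v\partial\sigma_v.$$
In the real case, maximality gives $|a_\rho|\le1$. Also, $\sigma_v$ is the only face of $Z$ containing $v$, so $\sum|b_v|\le(d+1)(|X_0|+1)$.

Thus in both cases $X'\subset\langle X_0\cup Z\rangle\subset S_{j+1}$. Every face of $X'$ has a ridge outside $H_{j+1}$, so $X'\subset L_j(X_0\cup Z)$. By (2), $|X_0|\ge|X'|-\varepsilon N$. Hence
$$\operatorname{rank}A_{S_J}\ge|Z|+|X_0|\ge(|H|-\varepsilon N)+(|X|-e_X(H)-2\varepsilon N).\qquad∎$$

*Proof of Theorem 2.* (a) Fix $p$ and $c$. Apply Lemma 7 over $\mathbb F_p$ to the constant tower $S_j=\langle X\rangle$. By (iii) and (1), every $X\subset Y_{m(c)}$ satisfies
$$\beta(X;\mathbb F_p)\le e_X(H)-|H|+3\varepsilon N\le\beta(X)+3\varepsilon N.$$
So $T(X)/pT(X)$ has dimension at most $3\varepsilon N$. For $p>p_0(\varepsilon)$ the same bound follows from $|T(X)|\le(d+1)^{N/2}$, as in [5, 13]. This covers all primes and all $m\le m(c)$.

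For $m>m(c)$, we have $\dim T_m/pT_m\le\dim H_{d-1}(Y_{m(c)};\mathbb F_p)$. By what we just proved and (K2), this is at most $4\varepsilon N$ if $c$ is large.

(b) Fix $c<c'<c_d$ and condition on $X=Y_{m(c')}$. Whp $X$ is good, has no big real cycle, and satisfies $\max_p\beta(X;\mathbb F_p)=o(N)$. If $p\nmid|T(X)|$, then $X$ has no big cycle mod $p$, by (1). Only $O(N)$ primes remain.

For each remaining prime, run the process backwards. While there is a big cycle mod $p$, there is a cycle with more than $\eta N$ faces. So the next deletion lowers $\beta(\cdot\,;\mathbb F_p)$ with probability bounded away from zero. The probability that a big cycle survives $m(c')-m(c)=\Omega(N)$ deletions is therefore $e^{-\Omega(N)}$.

By a union bound, whp no $Y_m$ with $m\le m(c)$ has a big cycle modulo any prime. Then $\beta(Y_m;\mathbb F_p)=\beta(Y_m)$ for all $p$, and $T_m=0$ by (1). ∎

## 4. Moderately small eigenvalues

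For $\delta=e^{-u}$, put
$$\Delta_u(X)=\sum_{\lambda>0}\frac{\delta}{\lambda+\delta},$$
where the sum is over the nonzero eigenvalues of $A_X^{\mathsf T}A_X$.

**Proposition 8.** There is a neighbourhood $I$ of $c_d$ such that whp
$$\Delta_u(Y_{m(c)})\le CNu^{-10}\qquad\text{for all }c\in I\text{ and }1\le u\le\tfrac1{20}\log n .$$

*Proof.* Write $A=A_Y$ and
$$P=\delta(AA^{\mathsf T}+\delta)^{-1},\qquad Q=\delta(A^{\mathsf T}A+\delta)^{-1}.$$
Then $\Delta_u=\operatorname{tr}Q-\beta=\operatorname{tr}P-\dim\ker A^{\mathsf T}$, and adding a face changes this by at most $1$. By Azuma's inequality and monotonicity in $u$, it suffices to prove $\mathbb E\Delta_u(Y)=O(Nu^{-10})$ for $Y\sim Y_d(n,c/n)$. We may assume that $u$ is large. Note that $n^{-1/4}\le\delta^5$.

For $\sigma\in Y$, put $a=\partial\sigma$ and $P'=P(Y-\sigma)$. Then
$$P=P'-\frac{P'aa^{\mathsf T}P'}{\delta+a^{\mathsf T}P'a},\qquad Q_{\sigma\sigma}=\frac{\delta}{\delta+a^{\mathsf T}P'a},\qquad Pa=Q_{\sigma\sigma}P'a.\tag{3}$$
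Since $\sum_wP_{vw}^2\le1$, symmetry gives $\mathbb EP_{vw}^2=O(1/n)$ for $v\ne w$. Hence
$$\Pr(|P_{vw}|>\delta^5)=O(\delta^{10})\qquad(v\ne w).\tag{4}$$

*Step 1: approximate independence.* For $s\ge\delta/2$, let $\chi_s$ equal $1$ on $[0,s]$, equal $0$ on $[2s,\infty)$, and be linear in between. For a ridge $v$ and a set $U$ of its vertices, put
$$F_U=\frac1{n-d}\sum_{j\notin v}\ \prod_{i\in U}\chi_s(P_{v-i+j,\,v-i+j}).$$
Let $D^\sigma=P(Y-\sigma)-P(Y)\succeq0$. By (3), $\operatorname{tr}D^\sigma\le1$ and
$$\sum_{\sigma\in Y}D^\sigma\preceq(d+2)\delta^{-2}PAA^{\mathsf T}P\preceq(d+2)\delta^{-1}\mathrm{Id}.$$
Deleting $\sigma$ changes $F_U$ by at most $(s(n-d))^{-1}\sum_wD^\sigma_{ww}$, where $w$ ranges over the $d(n-d)$ ridges $v-i+j$. The Efron–Stein inequality now gives $\operatorname{Var}F_U=O(\delta^{-3}/n)$.

By symmetry, $\mathbb EF_U=f_{|U|}$ depends only on $|U|$, and $f_{|U|+1}=\mathbb E[\chi_s(P_{vv})F_U]$ for $|U|<d$. By induction, when $U$ consists of all vertices of $v$,
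$$\mathbb E\big|F_U-(\mathbb E\chi_s(P_{vv}))^d\big|=O(\delta).\tag{5}$$

*Step 2: a gap.* Let $\alpha(s)=\Pr(P_{vv}\le s)$. Delete the $D$ faces through $v$, and call the resulting resolvent $P'$. It is independent of those faces. Its law is that of $P$ conditioned on $D=0$, an event of probability bounded below. So (4) and (5) apply to $P'$.

Write the deleted boundaries as $\pm(e_v+b_j)$. The Schur complement formula gives
$$P_{vv}^{-1}=1+\mathbf 1^{\mathsf T}(\delta+\Gamma)^{-1}\mathbf 1,\qquad\Gamma_{jk}=b_j^{\mathsf T}P'b_k.$$
With probability $1-O(\delta)$, we have $D\le u/8$ and all relevant off-diagonal entries of $P'$ are at most $\delta^5$ in absolute value. In that case $P_{vv}^{-1}$ is within a factor $2$ of
$$1+\sum_{j\le D}\Big(\delta+\sum_{w\in\operatorname{supp}b_j}P'_{ww}\Big)^{-1}.$$
Let $\delta\le s\le1$. If some $j$ has all $d$ entries $P'_{ww}\le2s$, then $P_{vv}\le us$. If no $j$ has all $d$ entries at most $s/2$, then $P_{vv}>s/u$. Applying (5) with $\chi_s$ and $\chi_{s/2}$, we get
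$$\alpha(s/u)-O(\delta)\le\Psi_c(\alpha(s))\le\alpha(us)+O(\delta).$$

Put $\alpha_i=\alpha(\delta^{2/3}u^i)$ for $0\le i\le u/(3\log u)$. Let $h_i$ be the distance from $\alpha_i$ to the nearest fixed point of $\Psi_c$. The fixed points are simple, so
$$h_i\le C(\alpha_{i+1}-\alpha_{i-1}+\delta).$$
The sequence $\alpha_i$ is nondecreasing. Hence, for each $h\ge u^{-10}$, only $O(1)$ indices have $h_i\in[h,2h]$. So all but $O(\log u)$ indices have $h_i\le u^{-10}$, and a long run of consecutive $\alpha_i$ lies near a single fixed point. With $\omega=u^{-10}$, we obtain $s\in[\delta^{2/3},\delta^{1/3}]$ such that
$$\Pr(\omega s<P_{vv}\le s/\omega)\le2\omega.\tag{6}$$

*Step 3: counting.* For $v\in\sigma\in Y$ and $a=\partial\sigma$, put $x_{v\sigma}=a_v(Pa)_v/\delta$. Then
$$\sum_\sigma x_{v\sigma}=1-P_{vv},\qquad\sum_vx_{v\sigma}=1-Q_{\sigma\sigma}.$$
Let $H=\{v:P_{vv}\le s\}$. Summing over $v\in H$ gives
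$$\operatorname{tr}Q=e_Y(H)-|H|+\sum_{v\in H}P_{vv}+\sum_{\sigma\in Y\setminus Y[H]}\Big(Q_{\sigma\sigma}+\sum_{v\in\sigma,\,v\in H}x_{v\sigma}\Big).\tag{7}$$
Every term of the last sum is $O(1/\delta)$. Consider first the faces for which $P(Y-\sigma)$ has an entry exceeding $\delta^5$ in absolute value between two distinct ridges of $\sigma$. By (4), they contribute $O(\delta N)$ in expectation.

For the other faces, put $\xi_v=P(Y-\sigma)_{vv}$ and $\Sigma=\delta+\sum_{v\in\sigma}\xi_v$. By (3), up to errors $O(\delta^4)$,
$$x_{v\sigma}=\frac{\xi_v}\Sigma,\qquad Q_{\sigma\sigma}=\frac\delta\Sigma,\qquad P_{vv}=\frac{\xi_v(\Sigma-\xi_v)}{\Sigma}.\tag{8}$$
So each of these faces contributes $O(1)$. By (6), for all but an expected $O(\omega N)$ of them, every $\xi_v$ is either *small* (at most $\omega s$) or *large* (more than $s/\omega$).

If at most one $\xi_v$ is large, then (8) gives $\sigma\in Y[H]$. If at least two are large, then the large ridges lie outside $H$, and $\sigma$ contributes $O(\omega)$. By (7) and (1), $\mathbb E(\operatorname{tr}Q-\beta)=O(\omega N)$. ∎

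## 5. The critical core

One round of *pruning* deletes all faces that have a free ridge. Pair each deleted face with one of its free ridges. Distinct faces receive distinct ridges.

In the Poisson tree, call a ridge *anchored* if it is the root of an infinite descending subtree in which each ridge has one child and each face has $d$ children. This has probability $a(c)$. The number of child faces whose $d$ children are all anchored is $\mathrm{Poisson}(ca(c)^d)$.

The *core* of the tree is what survives all rounds of pruning. A face lies in the core exactly when its $d+1$ ridges are anchored in the branches pointing away from it. This has probability $a(c)^{d+1}$. A ridge lies in the core with probability $\Pr(\mathrm{Poisson}(ca(c)^d)\ge2)$. At $c=c_d$, the core seen from one of its faces is $\mathcal T$.

Choose $m_\pm=m(c_d)\pm o(N)$ so that whp $m_-<\tau<m_+-\sqrt N$. Any sufficiently large $o(N)$ term will do. From now on:

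- $Y=Y_{m_+}$;
- $K$ is what remains of $Y$ after $r$ rounds of pruning;
- $V$ is the set of ridges of $K$.

Define $K(c),V(c)$ from $Y_{m(c)}$ in the same way. These increase with $c$. We let $r\le\log n$ tend to infinity so slowly that $(Y,K)$ converges locally to the Poisson tree with its core marked, and likewise $(Y_{m(c)},K(c))$ for every rational $c$.

Paired ridges lie outside $V$, so $K=Y[V]$. The equation $\varphi(t)=0$ says that $1-t-\mu t=\kappa$. Hence whp
$$|K|=(\kappa+o(1))N,\qquad|V|=(\kappa+o(1))N.$$

### 5.1 The core tree

Fix $\delta>0$, and let $P_v,Q_\sigma$ be the diagonal entries of $P,Q$ on the core tree. For $v\in\sigma$, let $\xi_{v\sigma}$ be the value of $P_v$ after $\sigma$ is deleted. Put
$$\Sigma_\sigma=\delta+\sum_{v\in\sigma}\xi_{v\sigma},\qquad y_{\sigma v}=(\Sigma_\sigma-\xi_{v\sigma})^{-1},\qquad x_{v\sigma}=\xi_{v\sigma}/\Sigma_\sigma.$$
The recursion in (K5) reads
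$$\xi_{v\sigma}^{-1}=1+\sum_{\rho\ni v,\ \rho\ne\sigma}y_{\rho v},\qquad P_v^{-1}=1+\sum_{\rho\ni v}y_{\rho v},\qquad Q_\sigma=\delta/\Sigma_\sigma.\tag{9}$$
Thus (8) holds exactly, $\sum_\sigma x_{v\sigma}=1-P_v$, and $\sum_vx_{v\sigma}=1-Q_\sigma$. At the root face, the $d+1$ variables $\xi_{v\sigma}$ are i.i.d.

Since $|V|/|K|\to1$, mass transport takes the form
$$\mathbb E\sum_{\sigma\ni v}F(v,\sigma)=\mathbb E\sum_{v\in\sigma}F(v,\sigma).$$
Here the core is rooted at a ridge on the left and at a face on the right.

By (K5), the empirical spectral measure of $A_K^{\mathsf T}A_K$ tends to $\nu$. Whp $\beta(Y)=o(N)$. So Proposition 8 and interlacing give, as $\delta\to0$,
$$\mathbb EP_v=\mathbb EQ_\sigma=\int\frac{\delta}{\lambda+\delta}\,d\nu=O\big(\log^{-10}(1/\delta)\big).\tag{10}$$

**Lemma 9.** As $\delta\to0$, the quantity $\min_{v\in\sigma}x_{v\sigma}$ at the root face is bounded away from zero in probability.

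*Proof.* By (10), it suffices to show that the ratio of two independent copies of $\xi$ is tight. Suppose not. Along a subsequence, the distance between two fixed quantiles of $\log\xi$ tends to infinity. Subdivide the interval between them into many long pieces and take a piece of least mass. Along a further subsequence, this gives $s=s(\delta)$, $L\to\infty$ and $\alpha\in(0,1)$ with
$$\Pr(\xi\le s/L)\to\alpha,\qquad\Pr(\xi>sL)\to1-\alpha.$$
Call these values small and large. Since $\delta/(\delta+\deg v)\le\xi_{v\sigma}\le1$, we have $\delta\ll s\ll1$.

By (9), with probability tending to one, $\xi$ is small exactly when some child face receives $d$ small values. Therefore
$$\alpha=\frac{1-e^{-\mu\alpha^d}}{1-t}.$$
So $b=(1-t)\alpha$ satisfies $b=1-e^{-c_db^d}$.

Let $H=\{v:P_v\le s\}$. With probability tending to one, $v\in H$ exactly when some face through $v$ receives small values from its other $d$ ridges. Apply mass transport to $\mathbf 1_H(v)x_{v\sigma}$. The ridge side is $\Pr(v\in H)+o(1)$. By (8) and (10), the face side is the probability of at most one large value, plus $o(1)$. Multiplying by $\kappa$ and passing to the limit gives
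$$b-tc_db^d=\frac{c_d}{d+1}b^{d+1}+c_db^d(1-t-b).$$
Since $c_db^d=-\log(1-b)$, this says $\varphi(1-b)=0$. So $1-b=t$ and $\alpha=1$, a contradiction. ∎

**Lemma 10.** $0<\int\log\lambda\,d\nu<\infty$.

*Proof.* The mean of $\nu$ is $d+1$, which gives the upper bound. For the lower bound, we identify the integral with a Bethe entropy (cf. [16]). Put
$$\mathcal B(\delta)=\mathbb E\log\Big(1+\sum_{\sigma\ni v}y_{\sigma v}\Big)+\mathbb E\log\Sigma_\sigma-\mathbb E\sum_{v\in\sigma}\log(1+\xi_{v\sigma}y_{\sigma v}).$$
By the spectral theorem, the logarithmic derivatives of $\xi$ and $y$ in $\delta$ are bounded by $1/\delta$. So we may differentiate under the expectation. We have
$$\frac{\xi_{v\sigma}}{1+\xi_{v\sigma}y_{\sigma v}}=P_v,\qquad \frac{y_{\sigma v}}{1+\xi_{v\sigma}y_{\sigma v}}=\frac1{\Sigma_\sigma}.$$
By mass transport, the terms containing $\xi'$ and $y'$ therefore cancel. This leaves $\mathcal B'(\delta)=\mathbb E\Sigma_\sigma^{-1}=\int(\lambda+\delta)^{-1}d\nu$. Letting $\delta\to\infty$ fixes the constant of integration, so $\mathcal B(\delta)=\int\log(\lambda+\delta)\,d\nu$.

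Next use $1-x=(1+\xi y)^{-1}$ and $x_{v\sigma}(1-x_{v\sigma})=P_v/\Sigma_\sigma$. With $g(x)=-x\log x+(1-x)\log(1-x)$, mass transport gives
$$\mathcal B(\delta)=\mathbb E\sum_{v\in\sigma}g(x_{v\sigma})-\mathbb E[P_v\log P_v]+\mathbb E[Q_\sigma\log(\delta/Q_\sigma)].$$
By (10), the last two terms tend to $0$ as $\delta\to0$. By Lemma 9, any subsequential limit in law of $(x_{v\sigma})_{v\in\sigma}$ is almost surely a probability vector with $d+1\ge3$ positive entries.

If $0<x<y$ and $x+y<1$, then
$$g'(x)-g'(y)=\log\frac{y(1-y)}{x(1-x)}>0.$$
Hence $g(x)+g(y)>g(x+y)$ whenever $x,y>0$ and $x+y<1$. For a positive probability vector $(x_0,\dots,x_d)$ it follows that $\sum_ig(x_i)>g(x_0)+g(1-x_0)=0$. So $\lim_{\delta\to0}\mathcal B(\delta)>0$. ∎

### 5.2 Sets of ridges that span as many faces as they have ridges

A face *crosses* $H$ if it has ridges both inside and outside $H$.

**Lemma 11.** For every $\varepsilon>0$ there is $\zeta>0$ such that whp every $H\subset V$ with $|H|,|V\setminus H|\ge2\varepsilon N$ is crossed by at least $\zeta N$ faces of $K$.

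*Proof.* Choose a rational $c<c_d$, close to $c_d$, such that $V'=V(c)$ has limiting density $b>0$ and whp $|V\setminus V'|\le\varepsilon N$. View $f=\mathbf 1_{V'}$ as a symmetric function on $[n]^d$. Write $\mathbf E$ for an average over vertices.

*Step 1: $V'$ is quasirandom.* We claim that whp
$$\sup\big|\mathbf E\,(f-b)\phi_1\cdots\phi_d\big|=o(1),\tag{11}$$
where $\phi_i:[n]^d\to[0,1]$ does not depend on the $i$th variable.

Replace $r$ by a large constant, and set $f(v)=0$ if some degree in the relevant neighbourhood of $v$ exceeds a large constant. This changes $f$ on an arbitrarily small fraction of the ridges. One face now affects only $O(1)$ values of $f$. By Azuma's inequality, a fixed deviation in (11) has probability $e^{-\Omega(N)}$ for each choice of the $\phi_i$. It suffices to check $\{0,1\}$-valued $\phi_i$, and there are only $2^{dn^{d-1}}$ choices. This proves (11).

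*Step 2: many potential faces cross.* We claim that there is $\gamma>0$ with the following property. Whp, for every $U\subset V'$ with $|U|,|V'\setminus U|\ge\varepsilon N$, the faces that have all ridges in $V'$ and cross $U$ have density at least $\gamma$.

Suppose instead that this density is $o(1)$ along a sequence satisfying (11). Put $g=\mathbf 1_U$ and $h=f-g$. Let $v_0,\dots,v_d$ be the ridges of a random ordered face. By (11),
$$o(1)=\mathbf E\,g(v_0)h(v_1)\prod_{i\ge2}f(v_i)=b^{d-1}\,\mathbf E\,\bar g\bar h+o(1),$$
where a bar denotes averaging over one variable.

Let $G=\mathbf 1\{\bar g\ge\bar h\}$, and let $G_i$ be $G$ evaluated on a $d$-tuple with its $i$th entry omitted. Then $\mathbf E|g-fG_i|=\mathbf E\min(\bar g,\bar h)=o(1)$. So $\mathbf Ef|G_1-G_i|=o(1)$, and (11) gives $\mathbf E|G_1-G_i|=o(1)$ for every $i$. By the Efron–Stein inequality, $G_1$ has variance $o(1)$. Thus $g$ is within $o(1)$ of $0$ or of $f$, a contradiction.

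*Step 3: sprinkling.* Condition on $Y_{m(c)}$. Every later face of $Y$ with all ridges in $V'$ belongs to $K$. For each $U$ as in Step 2, Chernoff's bound shows that at least $\gamma'N$ such faces cross $U$, except with probability $e^{-\gamma'N}$. Here $\gamma'>0$ is a constant.

The local limit of $K(c)$ is infinite, so $K(c)$ has $o(N)$ components. Fix a spanning forest of its ridge adjacency graph. A set $U$ is determined by the forest edges it cuts and one bit per component. Hence, for small $\zeta<\gamma'$, at most $e^{\gamma'N/2}$ sets $U$ are crossed by fewer than $\zeta N$ faces of $K(c)$. Take a union bound over these sets, and put $U=H\cap V'$. ∎

**Proposition 12.** For all $q,\varepsilon>0$ there is $\zeta>0$ such that whp every set of ridges $H$ with
$$|H|\ge qN,\qquad e_Y(H)\ge|H|-\zeta N$$
satisfies $|V\setminus H|\le\varepsilon N$.

*Proof.* It suffices to consider deterministic sequences of outcomes along which local convergence, Lemma 11 and $\beta(Y)=o(N)$ all hold. We assume $|H|\ge qN$ and $e_Y(H)\ge|H|-o(N)$, and we show $|V\setminus H|=o(N)$. Pass to a subsequence along which the incidence graph converges locally, with $K$, $H$ and the pairing marked.

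Put $H'=H\cap V$. Each pruned face in $Y[H]$ is paired with a ridge of $H\setminus V$. So $e_K(H')\ge|H'|-o(N)$. In the limiting core, this inequality and mass transport give
$$\Pr(\sigma\in K[H'])\ge\Pr(v\in H')\ge\Pr(\sigma\in K[H'])-\mathbb EQ_\sigma+\mathbb E\Big[\mathbf 1_{\{\sigma\text{ crosses }H'\}}\min_{v\in\sigma}x_{v\sigma}\Big].$$
Let $\delta\to0$. By (10) and Lemma 9, only $o(N)$ faces of $K$ cross $H'$. By Lemma 11, it remains to exclude $|H'|=o(N)$.

In that case $e_K(H')=o(N)$ by (1). So all but $o(N)$ ridges of $H$ are paired with faces of $Y[H]$. In the limit, follow the pairing from a root in $H$. With probability at least $q$, this produces an anchoring subtree whose ridges all avoid the core.

Every ridge of this subtree has exactly one child face with all children anchored, since two would put it in the core. But conditionally on the root being anchored, these faces form a branching process with offspring law $\mathrm{Poisson}(\mu)$ conditioned to be positive. The probability that all its offspring numbers equal one is zero. This is a contradiction. ∎

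## 6. The torsion at time $\tau-1$

For $m\le m_+$, put $K_m=Y_m\cap K$, and let $A_m$ be its boundary matrix with rows indexed by $V$. All cycles of $Y_m$ lie in $K_m$.

Let $U_m$ be the set of ridges outside $V$ that are not paired with a face of $Y_m$. A function on $V\cup U_m$ extends uniquely to a cochain that vanishes on $\partial\sigma$ for all $\sigma\in Y_m\setminus K$: solve for the paired ridges in reverse order of pruning. The extension map $E_m$ is an integer matrix of norm at most $d^r\sqrt N=n^{O(1)}$. Its transpose induces an isomorphism
$$\mathbb Z^N/B(Y_m)\cong\big(\mathbb Z^V/B(K_m)\big)\oplus\mathbb Z^{U_m}.\tag{12}$$

Let $\operatorname{Reg}_m\ge1$ be the covolume of $\mathbb Z^V\cap\ker A_m^{\mathsf T}$. It equals the covolume of the orthogonal primitive lattice $\mathbb Z^V\cap\mathbb RB(K_m)$. Therefore
$$|T_m|=\operatorname{covol}B(K_m)\,/\operatorname{Reg}_m.\tag{13}$$

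### 6.1 Dense towers force low arithmetic complexity

**Lemma 13.** Given $q,\varepsilon>0$, there is $J$ such that whp the following holds. Let $m\le m_+$, and let $(S_j)$ be a real tower with $Y_m\subset S_0$. Suppose that $S_0$ has density at least $q$ and that $\operatorname{rank}A_{S_J}\le m+\sqrt N$. Then there is a rational subspace $\mathcal W\subset\mathbb R^V$ such that:

(i) every cochain $x$ satisfies $\operatorname{dist}(x|_V,\mathcal W)\le\sqrt N\max_{\sigma\in S_J}|x\cdot\partial\sigma|$;

(ii) the singular values of $A_m^{\mathsf T}|_{\mathcal W}$ that lie in $(0,1]$ have product at least $e^{-\varepsilon N}$;

(iii) the lattice $\mathbb Z^V\cap\mathcal W\cap\ker A_m^{\mathsf T}$ has covolume at most $e^{\varepsilon N}$.

*Proof.* Take $\varepsilon_2\ll\varepsilon_1\ll\min(q,\varepsilon)$, and apply Lemma 7 to $X=Y_m$ with parameter $\varepsilon_2$. It gives $|H|\ge qN/2$ and $e_Y(H)\ge|H|-4\varepsilon_2N$. By Proposition 12, we may add $V\setminus H$ to $R$ and still have $|R|\le\varepsilon_1N$.

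For $v\in V\setminus R$, the equation $x\cdot\partial\sigma_v=0$ expresses $x_v$ as a signed sum of $d$ coordinates in $R$. These formulas, together with the identity on $V\cap R$, define an integer matrix $W:\mathbb R^R\to\mathbb R^V$. Its rows have $\ell_1$-norm at most $d$. Its image $\mathcal W$ satisfies (i). Delete redundant columns, so that $W$ is injective.

Both $W$ and $A_m^{\mathsf T}|_{\mathcal W}$ have rank at most $\varepsilon_1N$ and squared Hilbert–Schmidt norm $O(N)$. By the AM–GM inequality, for each of them the singular values exceeding $1$ have product at most
$$\Theta=(C/\varepsilon_1)^{\varepsilon_1N}.$$
In particular, $W$ expands volumes of any dimension by a factor at most $\Theta$.

The integer matrix $A_m^{\mathsf T}W$ has the same rank as $A_m^{\mathsf T}|_{\mathcal W}$, and its nonzero singular values have product at least $1$. So the product in (ii) is at least $\Theta^{-2}$.

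The rows of $A_m^{\mathsf T}W$ have length at most $d(d+1)$. By Hadamard's inequality, its integer kernel has covolume at most $(d(d+1))^{\varepsilon_1N}$. The map $W$ sends this kernel onto a finite-index sublattice of the lattice in (iii). Both (ii) and (iii) follow for small $\varepsilon_1$. ∎

For $\gamma>0$, define the approximate closure
$$\operatorname{cl}_\gamma(X)=\{\sigma:\operatorname{dist}(\partial\sigma,\mathbb RB(X))\le e^{-\gamma N}\}.$$

**Proposition 14.** Fix $q,\gamma,\varepsilon>0$. Whp every $m\le m_+$ for which $\operatorname{cl}_\gamma(Y_m)$ has density at least $q$ satisfies
$$\operatorname{Reg}_m\le e^{\varepsilon N}\qquad\text{and}\qquad\operatorname{cl}_\gamma(Y_m)=\operatorname{cl}(Y_m).$$

*Proof.* We may assume $\varepsilon<\gamma/4$. The sets
$$S_j=\{\sigma:\operatorname{dist}(\partial\sigma,\mathbb RB(Y_m))\le\Lambda^je^{-\gamma N}\}$$
form a tower. Suppose that $h$ faces of $S_J$ are independent modulo $Y_m$. Together with a basis chosen from $Y_m$, they span an integer lattice of covolume at most $(d+1)^{N/2}(\Lambda^Je^{-\gamma N})^h$. This covolume is at least $1$, so $h=O(1)$. Hence Lemma 13 applies.

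Let $x\in\ker A_m^{\mathsf T}$ be a unit vector. Then $E_m(x,0)$ is a cocycle of $Y_m$, so (i) gives $\operatorname{dist}(x,\mathcal W)\le e^{-\gamma N/2}$. The projection $x'$ of $x$ to $\mathcal W$ satisfies $\|A_m^{\mathsf T}x'\|\le e^{-\gamma N/3}$. By (ii), $x'$ is within $o(1)$ of $\mathcal W\cap\ker A_m^{\mathsf T}$, and hence so is $x$. This holds for every such $x$, so $\ker A_m^{\mathsf T}\subset\mathcal W$. Now (iii) bounds the regulator.

Let $\sigma\in\operatorname{cl}_\gamma(Y_m)$, and write $E_m^{\mathsf T}\partial\sigma=(b,b')\in\mathbb Z^V\oplus\mathbb Z^{U_m}$. The projection of this vector to $\ker A_m^{\mathsf T}\oplus\mathbb R^{U_m}$ has norm at most $e^{-\gamma N/2}$. So $b'=0$, and $b$ is within $e^{-\gamma N/2}$ of $\mathbb RB(K_m)$. An integer vector outside $\mathbb RB(K_m)$ is at distance at least $1/\operatorname{Reg}_m$ from it. Hence $b\in\mathbb RB(K_m)$, and $\sigma\in\operatorname{cl}(Y_m)$. ∎

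### 6.2 The hitting time

Take $\eta$ from Lemma 4 for $c=c_d+1$. Fix a constant $q_*>0$ with $4q_*\le\eta N/m_+$. Let $\tau^+$ be the first $m\ge\tau$ for which $\langle Y_m\rangle$, taken over $\mathbb R$, has density greater than $q_*$.

**Lemma 15.** $\tau^+-\tau$ is bounded in probability.

*Proof.* Let $\mathcal N_m$ be the event that $Y_m$ is good, has a big real cycle, and $\langle Y_m\rangle$ has density at most $q_*$. The times at which this event holds form an interval. Put $D=\sum_{m\le m_+}\Pr(\mathcal N_m)$.

Given $Y_m$, the last face $\sigma_m$ is uniform in $Y_m$. On $\mathcal N_m$, Lemma 5 shows that $\sigma_m\in\langle Y_{m-1}\rangle$ with conditional probability at least $4q_*$. Hence
$$4q_*D\le\sum_{m\le m_+}\Pr(\mathcal N_m\setminus\mathcal N_{m-1})+\sum_{m\le m_+}\Pr\big(\mathcal N_{m-1},\ \sigma_m\in\langle Y_{m-1}\rangle\big)\le1+2q_*D.$$
So $D\le1/(2q_*)$, and Markov's inequality finishes the proof. ∎

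Let $Y^\circ$ be $Y_{\tau-1}$ with the lexicographically last face of each sphere removed. Whp its boundaries are linearly independent and generate $B(Y_{\tau-1})$.

**Proposition 16.** Whp $\log\operatorname{Reg}_{\tau-1}=o(N)$, and the least singular value of $A_{Y^\circ}$ is at least $e^{-o(N)}$.

*Proof.* Fix $\gamma>0$, an integer $k$, and $0<q\le q_*$. Call a complex $X$ *rich* if $\operatorname{cl}_\gamma(X)$ has density greater than $q$. Let $\vartheta$ be the first time at which $Y_m$ is rich. Call $m\le m_+$ *exceptional* if
$$Y_m\text{ is not rich},\qquad\sigma_{m+1}\in\operatorname{cl}_\gamma(Y_m),\qquad Y_{m+k}-\sigma_{m+1}\text{ is rich}.$$
Moving $\sigma_{m+1}$ to position $m+k$ preserves the law of the process. So
$$\Pr(m\text{ is exceptional})=\Pr\big(m<\vartheta<m+k,\ \sigma_{m+k}\in\operatorname{cl}_\gamma(Y_m)\big)\le2q\Pr(m<\vartheta<m+k).$$
Summing over $m$, an exceptional time exists with probability at most $2qk$.

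Let $\mathcal E$ be the event that no time is exceptional, $\tau^+\le\tau+k-2$, and the conclusion of Proposition 14 holds. By Lemma 15, we can make $\limsup\Pr(\mathcal E^c)$ arbitrarily small by taking $k$ large and then $q$ small.

*The regulator.* We have $\sigma_\tau\in\operatorname{cl}(Y_{\tau-1})$, so deleting $\sigma_\tau$ does not change the span of $Y_{\tau-1+k}$. On $\mathcal E$, the time $\tau-1$ is not exceptional, so $Y_{\tau-1}$ is rich. Proposition 14 now bounds $\operatorname{Reg}_{\tau-1}$.

*The least singular value.* Let $\mathcal A$ be the event that $\tau\le m_+$, $Y_\tau$ is good, and some unit chain $z$ on $Y^\circ$ has $\|\partial z\|\le e^{-2\gamma N}$. Condition on $\tau$, $Y_{\tau-1}$ and $\sigma_\tau$. On $\mathcal A$, the face $\rho=\sigma_{\tau-1}$ is uniform in $Y_{\tau-1}$.

By Lemma 5, with conditional probability at least $q_*$, the face $\rho$ lies in no sphere and $|z_\rho|\ge1/\Lambda$. In that case
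$$0<\operatorname{dist}(\partial\rho,\mathbb RB(Y_{\tau-2}))\le\Lambda e^{-2\gamma N}.$$
It follows that $\rho\in\operatorname{cl}_\gamma(Y_{\tau-2})\setminus\operatorname{cl}(Y_{\tau-2})$, and that
$$\langle Y_{\tau-2+k}\rangle\subset\operatorname{cl}_\gamma(Y_{\tau-2+k}-\rho).$$
On $\mathcal E$, the first fact and Proposition 14 show that $Y_{\tau-2}$ is not rich. The second fact then makes $\tau-2$ exceptional, which is impossible on $\mathcal E$. Hence $q_*\Pr(\mathcal A)\le\Pr(\mathcal E^c)$, and so $\Pr(\mathcal A)\to0$. ∎

### 6.3 The determinant

**Lemma 17.** For fixed $u\ge1$, whp the nonzero eigenvalues of $A_{\tau^+}^{\mathsf T}A_{\tau^+}$ satisfy
$$\sum_{\lambda>0}\log_+(e^{-u}/\lambda)\le CNu^{-9}+o(N).$$

*Proof.* Write $A=A_{\tau^+}$. The sum equals
$$\int_u^\infty\#\{0<\lambda\le e^{-w}\}\,dw.$$
The Gram matrix of $K_{\tau^+}$ is a principal submatrix of that of $Y_{\tau^+}$, and the two have the same nullity. By interlacing and Proposition 8, the range $w\le2\log^3n$ contributes at most $CNu^{-9}+O(N\log^{-7}n)$.

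For the remaining range, apply Lemma 13 to the tower $S_0=\langle Y_{\tau^+}\rangle$, $S_{j+1}=\langle S_j\rangle$. Every face of $S_J$ has a filling in $Y_{\tau^+}$ of $\ell_1$-norm at most $\Lambda^{J+1}$. Applying (i) to $E_{\tau^+}(x,0)$ gives
$$\operatorname{dist}(x,\mathcal W)\le\Lambda^{J+2}\|A^{\mathsf T}x\|\qquad(x\in\mathbb R^V).$$

List the singular values of $A^{\mathsf T}$ on $\mathbb R^V$ and on $\mathcal W$, including zeros, as $s_1\le s_2\le\cdots$ and $s'_1\le s'_2\le\cdots$. Suppose $s_i\le e^{-\log^3n}$. Projection to $\mathcal W$ almost preserves norms on the span of the first $i$ singular vectors. The min–max principle then gives
$$s_i\le s_i'\le\Lambda^{J+3}s_i\le\sqrt{s_i}.$$
By (ii), the nonzero $s_i\le e^{-\log^3n}$ have product at least $e^{-2\varepsilon N}$. Since $\varepsilon$ is arbitrary, the remaining range contributes $o(N)$. ∎

Let $G$ be the Gram matrix of $Y^\circ\cap K$. It is obtained from $A_{\tau^+}^{\mathsf T}A_{\tau^+}$ by deleting $k$ rows and the corresponding columns. By Lemma 15 and (K3), $k$ is bounded in probability. Since $G$ is nonsingular, the larger matrix has nullity at most $k$.

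The $k$ smallest eigenvalues of $G$ are at least $e^{-o(N)}$, by Proposition 16. By interlacing, the others dominate distinct nonzero eigenvalues of the larger matrix. So the bound of Lemma 17 also holds for $G$.

The matrix $G$ has order $(\kappa+o(1))N$ and trace $O(N)$. Its empirical spectral measure tends to $\nu$, because $Y^\circ\cap K$ differs from $K$ in $o(N)$ faces. The logarithm is thus uniformly integrable at both ends, and
$$\frac1N\log\det G\to\kappa\int\log\lambda\,d\nu=2\theta_d$$
in probability. By (13) and Proposition 16, whp
$$\log|T_{\tau-1}|=\tfrac12\log\det G-\log\operatorname{Reg}_{\tau-1}=(\theta_d+o(1))N.\tag{14}$$

## 7. The remaining times

**Proposition 18.** For every $c_0>c_d$, whp $\max_{m\ge m(c_0)}\log|T_m|=o(N)$.

*Proof.* Put $O_k(X)=\{\sigma:k!\,\partial\sigma\in B(X)\}$. We first show that most core ridges have large degree in this complex.

Call step $m$ *dependent* if $\sigma_m\in\operatorname{cl}(Y_{m-1})$. Consider the index in $B(Y_m)$ of the lattice generated at the independent steps. An independent step leaves this index unchanged. A dependent step multiplies it by the order of $\partial\sigma_m$ in $T_{m-1}$. The index never exceeds $(d+1)^{N/2}$. So only $O(N/\log k)$ dependent steps have order greater than $k$.

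By exchangeability, $\Pr(\sigma_m\in O_k(Y_{m-1}))$ is nondecreasing in $m$. Fix a rational $c>c_d$ and $q>0$, and put $m=m(c)$. Average over the times in $[m(c'),m]$, with $c'<c$ close to $c$, and use (K2). For large $k$ and $n$ this gives
$$\Pr\big(\sigma_m\in O_k(Y_{m-1})\big)\ge a(c)^{d+1}-q.$$
On this event $\sigma_m$ lies in a cycle, and hence in $K(c)$. Moreover, $\Pr(\sigma_m\in K(c))=a(c)^{d+1}+o(1)$. The probability that $\sigma_m$ lies in $O_k(Y_{m-1})$ and has a ridge of degree less than $qn$ there is $O(q)$. Therefore
$$\mathbb E\,\#\{v\in V(c):v\text{ has degree less than }qn\text{ in }O_k(Y_{m(c)})\}=O(qN).\tag{15}$$

Fix $\varepsilon>0$. The limiting density of $V(c)$ is continuous for $c>c_d$ and tends to $1$. Choose rationals $c_1<\dots<c_\ell$ with $c_1\in(c_d,c_0)$ such that whp $|V(c_{i+1})\setminus V(c_i)|\le\varepsilon N$ for all $i$. Here $c_{\ell+1}=\infty$, and $V(\infty)$ is the set of all ridges. Choose $q$ small and $k$ large. By (15), with probability at least $1-\varepsilon$, for every $i$ all but $2\varepsilon N$ ridges of $V(c_{i+1})$ have degree at least $qn$ in $O_k(Y_{m(c_i)})$.

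Let $m(c_i)\le m\le m(c_{i+1})$ and $V'=V(c_{i+1})$. By Lemma 6, there is a set $R$ of at most $3\varepsilon N$ ridges such that each $v\in V'\setminus R$ has a face $\sigma_v\in O_k(Y_m)$ whose other ridges lie in $R$.

Let $\Gamma$ be the quotient of $\mathbb Z^{V'\cup R}$ by $B(Y_m[V'])$ and the $\partial\sigma_v$. Eliminating the generators outside $R$ gives relators of length at most $d(d+1)$. So the torsion of $\Gamma$ has order at most $(d(d+1))^{3\varepsilon N}$.

As in (12), $T_m$ is the torsion of $\mathbb Z^{V'}/B(Y_m[V'])$, so it maps to the torsion of $\Gamma$. An element of the kernel is represented by a combination of the $\partial\sigma_v$, and is therefore killed by $k!$. By Theorem 2(a), the kernel has order at most $(k!)^{o(N)}$. Hence $\log|T_m|\le C\varepsilon N+o(N)$, uniformly in $m$. ∎

*Proof of Theorem 1.* By Lemma 10, (14) and Proposition 18, only the upper bound on the maximum remains. By Theorem 2(b) and Proposition 18, we may choose $m_\pm$ so that whp $\log|T_m|=o(N)$ uniformly outside $[m_-,m_+]$.

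Inside this interval, $K_m$ differs from $K$ in $o(N)$ faces, and $\beta(K_m)=o(N)$. The order $|T_m|$ is at most the absolute value of any nonzero minor of $A_m$ of maximal size. So it is at most the product of the nonzero singular values. For fixed $\delta\in(0,1)$, uniformly in $m$,
$$2\log|T_m|\le\log\det(A_m^{\mathsf T}A_m+\delta)+\beta(K_m)\log\frac1\delta=\kappa N\int\log(\lambda+\delta)\,d\nu+o(N).$$
Let $\delta\to0$. ∎

## 8. Proof of Theorem 3

We use a coned Möbius band. This adapts the pentagon cocycles that Mészáros [11] used for determinantal hypertrees.

Let $Y\sim Y_d(n,c/n)$ with $c>c_d$. Fix a set $\Delta$ of $d-2$ vertices, five further vertices indexed by $\mathbb Z/5$, and one more vertex $w$. Put
$$\rho_i=\Delta\cup\{i,i+1,i+2\},\qquad e_i=\Delta\cup\{i,i+1\},\qquad M=\{\rho_0,\dots,\rho_4\}.$$
With the orientations as listed, $\partial\rho_i$ equals $\pm(e_i+e_{i+1})$ plus a combination of ridges that are not among the $e_j$. Let $F$ be the set of these other ridges.

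Let $\mathcal A$ be the event that every $e_i$ has degree zero in $Y$ and that $w*f\in\operatorname{cl}(Y)$ for all $f\in F$.

*The event $\mathcal A$ has probability bounded below.* Call a ridge $k$-anchored if it is the root of an anchoring tree of depth $k$. The limiting probability $a_k$ of this event decreases to $a(c)$. Suppose a fixed face $\sigma$ lies in $\operatorname{cl}(Y)\setminus Y$. Then it lies in a cycle of $Y+\sigma$, so outside an event of probability $o(1)$ all its ridges are $k$-anchored. By (K2) and (K4), the converse implication fails with probability at most $a_k^{d+1}-a(c)^{d+1}+o(1)$.

The faces $w*f$ have a bounded number $h$ of ridges in total, and none of them is an $e_i$. Using (K4) and letting $k\to\infty$, we get
$$\liminf\Pr(\mathcal A)\ge e^{-5c}a(c)^h>0.$$

*On $\mathcal A$, the complex $Y\cup M$ has 2-torsion.* Let $z_i=\partial(w*e_i)$. Since $\partial\rho_i=\partial(w*\partial\rho_i)$, each $z_i+z_{i+1}$ is a torsion class in $H_{d-1}(Y\cup M;\mathbb Z)$. The alternating sum of these five classes is $2z_0$, so $z_0$ is torsion. The indicator of $\{e_0,\dots,e_4\}$ is a mod $2$ cocycle of $Y\cup M$ that takes the value $1$ on $z_0$. So $z_0$ has even order.

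*Removing the planted copy.* Let $Z$ count the copies of $M$ in $Y$. Any $j\ge1$ faces of $M$ span at least $j$ vertices, so $\mathbb EZ^2=O((\mathbb EZ)^2)$. Let $\mathcal E$ be the event that $Y$ has 2-torsion. By symmetry and the Cauchy–Schwarz inequality,
$$\Pr(\mathcal A)\le\Pr(\mathcal E\mid M\subset Y)=\frac{\mathbb E[Z\mathbf 1_{\mathcal E}]}{\mathbb EZ}\le C\Pr(\mathcal E)^{1/2}.\qquad∎$$
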